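# The volume spectrum of the disk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all the $p$-widths of the Euclidean unit disk. The $p$-width is the greatest length of a union of diameters and inscribed regular star polygons whose index is at most $p$, where the index counts crossings, reflections and unstable directions. The same formula holds for geodesic disks in the hyperbolic plane and in the open hemisphere. We deduce the two-term Weyl law $\omega_p(D)=\pi\sqrt p-\pi+O(p^{-1/6})$.

## 1. Introduction

### 1.1. Previous results

The $p$-widths $\omega_1\le\omega_2\le\cdots$ of a compact surface, defined in §2.1, are Gromov's nonlinear analogue of the Laplace eigenvalues. The problem of finding them for the unit disk $D$ goes back to Guth [G, p. 1974]; see also [CM, Remark 1.6] and [CC, §1]. To my knowledge, the best previous results are the following.

- $\omega_p(D)\le\pi q$ for $p\le (q^2+3q)/2$ (Guth [G]).
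- $\omega_1(D)=\omega_2(D)=2$ and $\omega_3(D)=\omega_4(D)=4$ (Donato [D]).
- $\omega_5(D)>4$ (Donato–Montezuma [DM]).
- $\omega_p(D)=\pi\sqrt p+o(\sqrt p)$ (Liokumovich–Marques–Neves [LMN], with the constant due to Chodosh–Mantoulidis [CM]).

The whole sequence is known for the round sphere [CM], and for its Zoll deformations, the projective plane and the hemisphere (Marx-Kuo; see [MK] and its references). Very recently Sun [S] found it for flat tori and their finite quotients. In all these examples the boundary is empty or piecewise geodesic. For smooth planar domains, even the statement that each width is a sum of lengths of billiard trajectories is a conjecture [CC, Conjecture 1].

### 1.2. New results

For coprime integers $n,k$ with $0<k<n/2$, the *star polygon* $\{n/k\}$ is the closed billiard trajectory made of $n$ chords, each subtending the angle $2\pi k/n$. In the unit disk its length is $2n\sin(\pi k/n)$.

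A *configuration* $\Gamma$ consists of $d\ge0$ diameters and finitely many star polygons $\{n_a/k_a\}$, with repetitions allowed. Its *index* is
$$
I(\Gamma)=\binom{d+1}{2}+\sum_a(2dk_a+n_a-1)+\sum_{a,b}\min(n_ak_b,\,n_bk_a). \tag{1.1}
$$
The last sum runs over ordered pairs, including $a=b$.

**Theorem A.** *Let $D$ be a closed geodesic disk in the Euclidean plane, in the hyperbolic plane, or in an open hemisphere. For every $p\ge1$,*
$$
\omega_p(D)=\max\{\operatorname{length}(\Gamma): I(\Gamma)\le p\}.
$$

The maximum is over finitely many combinatorial types. For the unit disk it gives:

| $p$ | 1, 2 | 3, 4 | 5 | 6, 7 | 8, 9 | 10, 11 | 12, 13 | 14 | 15 | 16 |
|---|---|---|---|---|---|---|---|---|---|---|
| $\omega_p$ | $2$ | $4$ | $3\sqrt3$ | $6$ | $2+3\sqrt3$ | $8$ | $4+3\sqrt3$ | $4+4\sqrt2$ | $10$ | $6\sqrt3$ |

In particular, the billiard conjecture holds for the disk for every $p$.

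**Theorem B.** *For the Euclidean unit disk,*
$$
\omega_p(D)=\pi\sqrt p-\pi+O(p^{-1/6}).
$$

The constant term is $-|\partial D|/2$. By contrast, the constant term announced in [S] for a quotient $Q$ of a flat torus is $-|\partial Q|/4$.

### 1.3. Ideas and credit

One starting point for (1.1) is the work of Liu and Wei [LW] on the elliptic sine-Gordon equation. They show that a solution of finite Morse index is a smoothed arrangement of $n$ lines, and that its index is the number $\binom n2$ of crossings. They classify solutions by scattering data read along a transversal line. These data consist of a discrete spectrum, which is unchanged when the line moves, and of phases.

We carry the crossing count over to sharp interfaces. The rule that each crossing contributes one to the index leads to (1.1). Indeed, when the components of $\Gamma$ are in general position, $I(\Gamma)$ is the sum of the number of crossings, the number of polygon vertices, and the Morse indices of the components. These Morse indices are $1$ for a diameter and $n-1$ for $\{n/k\}$. A bound by $p$ for the analogous sum on closed surfaces, without multiplicities, is proved in [MSS].

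The proof loosely resembles the scattering picture. We read an interface along test curves that follow billiard trajectories. Minimal numbers of sign changes give discrete data. Once these data are fixed, the sign changes define a phase in $S^1$ (Lemma 2.2). The Borsuk–Ulam theorem then reduces both inequalities in Theorem A to counting the possible data. No theorem about the sine-Gordon equation is needed.

Several other ideas are borrowed. The shape of the formula was also suggested by the ECH capacities of concave toric domains [CCFHR] and of the Lagrangian bidisk [R]. Polynomial sweepouts are due to Gromov and Guth. The functions $\delta$ below are discrete versions of Mañé's potential in Aubry–Mather theory. Lemmas 4.1–4.3 are a version, for curves with multiplicity, of Sun's lattice polygon argument [S], using a crossing norm as in Schrijver [Sch]. Sun uses that argument for lower bounds. We apply it *outside* the disk to get an upper bound *inside*.

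## 2. Preliminaries

We use projective coordinates (Euclidean, Klein or gnomonic). Thus $D=\{|z|\le1\}$ carries a smooth rotationally invariant metric $g$ whose geodesics are chords.

### 2.1. Widths

A *colouring* is a function $u:D\to\{\pm1\}$ such that $\{u=1\}$ has finite perimeter. Its mass $\mathbf M(u)$ is the $g$-perimeter of this set in the interior of $D$. Relative mod 2 cycles are colourings up to sign, and the flat topology is induced by $L^1$; see [LMN, §2] and [CC, §2].

A *$p$-sweepout* therefore consists of:

- a finite cubical complex $X$ (a subcomplex of a subdivided cube) and a double cover $\tilde X\to X$ whose class $\lambda\in H^1(X;\mathbb Z_2)$ satisfies $\lambda^p\ne0$;
- an $L^1$-continuous family of colourings $u_x$, $x\in\tilde X$, with $u_{-x}=-u_x$, where $x\mapsto-x$ is the deck transformation.

One also requires no concentration of mass: the mass in balls of radius $r$ tends to zero uniformly as $r\to0$. The width $\omega_p(D)$ is the infimum of $\sup_x\mathbf M(u_x)$ over all $p$-sweepouts.

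Call $u$ *polygonal* if its interface is a finite union of segments. Every colouring is an $L^1$-limit of polygonal colourings with converging masses. This follows from the standard smooth approximation in [AFP, Theorem 3.42 and Remark 3.43].

### 2.2. Crofton's formula and the index

For $0<s<\frac12$, let $\ell(s,\theta)$ be the chord from $e^{i(\theta-\pi s)}$ to $e^{i(\theta+\pi s)}$. We call $s$ its *parameter*, and give diameters the parameter $\frac12$.

Crofton's formula [Sa] provides a finite measure $\mu$ on $(0,\frac12)$, with smooth density, such that every rectifiable curve $C\subset D$ satisfies
$$
\operatorname{length}_g(C)=\frac12\int\#\big(C\cap\ell(s,\theta)\big)\,d\nu,\qquad d\nu=d\mu(s)\,\frac{d\theta}{2\pi}. \tag{2.1}
$$
Moreover, the $\nu\times\nu$-measure of the pairs of chords that meet in a Borel set $E$ is a constant multiple of $\operatorname{area}_g(E)$. For the Euclidean unit disk, $d\mu=2\pi^2\sin(\pi s)\,ds$.

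A chord of parameter $\beta$ meets $\ell(s,\theta)$ for a fraction $2\min(s,\beta)$ of all $\theta$. Hence
$$
\operatorname{length}(\Gamma)=\int\varphi_\Gamma\,d\mu,\qquad\text{where }\ \varphi_\Gamma(s)=d\cdot s+\sum_a\min(n_as,k_a). \tag{2.2}
$$

For a continuous function $\varphi:(0,\frac12)\to[0,\infty)$, put
$$
Y(\varphi)=\{(m,k)\in\mathbb Z\times\mathbb Z_{\ge0}:\ |m|s+k<\varphi(s)\text{ for some }s\}.
$$

**Lemma 2.1.**

(a) *Let $\beta_1\ge\beta_2\ge\cdots$ be the parameters of all chords of $\Gamma$, followed by zeros. Write $\operatorname{den}\beta$ for the reduced denominator of $\beta$, with $\operatorname{den}0=1$. Then*
$$
\#Y(\varphi_\Gamma)=I(\Gamma)=\sum_{i\ge1}\Big((2i-1)\beta_i+1-\frac1{\operatorname{den}\beta_i}\Big). \tag{2.3}
$$

(b) *If $S\subset\mathbb Z\times\mathbb Z_{\ge0}$ is finite and contains a point with $k=0$, then $\min_{(m,k)\in S}(|m|s+k)=\varphi_\Gamma(s)$ on $(0,\frac12)$ for some configuration $\Gamma$.*

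*Proof.* (a) We have $\varphi_\Gamma(s)=\sum_i\min(s,\beta_i)$. For $m\ge0$, the maximum of $\varphi_\Gamma(s)-ms$ on $[0,\frac12]$ is $h(m)=\sum_{i>m}\beta_i$, attained at $s=\beta_{m+1}$. Thus $\#Y(\varphi_\Gamma)=\sum_{m\in\mathbb Z}\lceil h(|m|)\rceil$. Without the rounding, this sum is
$$
\sum_i(2i-1)\beta_i=\sum_{i,j}\min(\beta_i,\beta_j)=\frac{d^2}2+2d\sum_ak_a+\sum_{a,b}\min(n_ak_b,n_bk_a).
$$
List the chords of each polygon consecutively. As $m$ runs through the positions occupied by one polygon $\{n/k\}$, the fractional part of $h(m)$ takes each of the values $0,\frac1n,\dots,\frac{n-1}n$ once. Rounding at these $m$ and their negatives therefore adds $n-1$. Rounding at the indices $|m|\le d$ adds $d/2$. This proves both equalities.

(b) The minimum is concave, nondecreasing and piecewise linear, and it vanishes at $0$. Its slopes and intercepts are integers. At a break point $k/n\in(0,\frac12)$, written in lowest terms, the slope drops by an integer $t$ and the intercept rises by $tk/n$. Hence $n\mid t$. Take $t/n$ copies of $\{n/k\}$ for each break point, and let $d$ be the last slope. ∎

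### 2.3. The phase lemma

Let $\tilde X\to X$ be a double cover of a finite complex, and give $\tilde X$ an invariant metric. Call an invariant subset $B\subset\tilde X$ *elementary* if it carries an odd, locally constant function $B\to\{\pm1\}$. The set $B$ need not be open or closed.

If $B_\pm$ are the level sets of this function, then $\operatorname{dist}(\cdot,B_-)-\operatorname{dist}(\cdot,B_+)$ is odd, continuous on $\tilde X$, and nonzero on $B$. So a union of $r$ elementary sets admits an odd continuous map to $S^{r-1}$. In particular,
$$
\text{if an open set $U$ is a union of $r$ elementary sets, then $\lambda^r=0$ on $U/\pm$.} \tag{2.4}
$$

**Lemma 2.2.** *Let $B\subset\tilde X$ be invariant. Suppose that each $x\in B$ is assigned a nonempty set $A_x=A_{-x}\subset\mathbb R^2$, signs $\sigma_x=-\sigma_{-x}:A_x\to\{\pm1\}$, and a function $\delta_x=\delta_{-x}:A_x\times A_x\to\mathbb Z$. Assume the following.*

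1. *$\delta_x$ satisfies the triangle inequality, and for all $a,b\in A_x$,*
$$\delta_x(a,b)+\delta_x(b,a)=0,\qquad (-1)^{\delta_x(a,b)}=\sigma_x(a)\sigma_x(b).$$
2. *Given $a,b\in A_x$, all $x'\in B$ sufficiently near $x$ satisfy $a,b\in A_{x'}$, $\sigma_{x'}(a)=\sigma_x(a)$ and $\delta_{x'}(a,b)\le\delta_x(a,b)$.*

*Then $\delta_x(a,b)+\delta_x(b,c)=\delta_x(a,c)$, the numbers $\delta_x(a,b)$ are locally constant in $x$, and $B$ is a union of two elementary sets.*

*Proof.* Antisymmetry turns the triangle inequality and the inequality in (2) into equalities. The sets $V_a=\{x\in B:a\in A_x\}$ form an invariant open cover of the metric space $B$. Let $(\rho_b)$ be a locally finite invariant partition of unity subordinate to it. For $x\in V_a$ put
$$
\Theta(x)=\sigma_x(a)\exp\Big(\pi i\sum_b\rho_b(x)\,\delta_x(b,a)\Big).
$$
By additivity and the parity condition, this does not depend on $a$. So $\Theta:B\to S^1$ is continuous and odd. The sets $\{\operatorname{Re}\Theta\ne0\}$ and $\{\operatorname{Im}\Theta\ne0\}$ are elementary and cover $B$. ∎

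If $\delta$ satisfies the triangle inequality and vanishes on the diagonal, we call $a$ and $b$ *linked* when $\delta(a,b)+\delta(b,a)=0$. This is an equivalence relation.

## 3. The lower bound

**Proposition 3.1.** *If $\varphi:(0,\frac12)\to[0,\infty)$ is continuous and $\#Y(\varphi)\le p$, then $\omega_p(D)\ge\int\varphi\,d\mu$.*

*Proof.* The hypothesis implies $\varphi\le p$. Suppose that, for some $\eta>0$, every member $u$ of some $p$-sweepout satisfies
$$
\mathbf M(u)<\int\varphi\,d\mu-2\eta. \tag{3.1}
$$
We will cover $\tilde X$ by at most $p$ elementary sets, contradicting (2.4).

**Step 1: test loops.** Fix a positive integer $W$ with $W\eta\ge\int\varphi\,d\mu$. For irrational $s\in(0,\frac12)$, put $N=\lfloor W/s\rfloor\ge2W$. Consider the consecutive billiard chords
$$
\ell_i=\ell(s,\theta+2\pi is),\qquad 0\le i\le N+1 .
$$
Since $0<(N+1)s-W<s$, the chords $\ell_0$ and $\ell_{N+1}$ cross. The *test loop* $\gamma(s,\theta)$ starts at this crossing and follows $\ell_0$ to its end. It then runs through the $N$ *full chords* $\ell_1,\dots,\ell_N$, and follows $\ell_{N+1}$ back to the crossing. It lies in the annulus $\cos\pi s\le|z|\le1$ and winds $W\ge Ns$ times around $0$.

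For a polygonal colouring $u$, let $n_u(\ell)$ be the number of sign changes of $u$ on $\ell$. Call the test loop *good* for $u$ if
$$
\Psi(s,\theta):=\frac1{2N}\sum_{i=0}^{N+1}n_u(\ell_i)<\varphi(s).
$$
If $u$ satisfies (3.1), then (2.1) gives
$$
\int\Psi\,d\nu\le(1+1/W)\,\mathbf M(u)\le\int\varphi\,d\mu-\eta .
$$
Since $\varphi-\Psi\le p$, the good parameters $(s,\theta)$ have $\nu$-measure at least $\eta/p$.

**Step 2: a compatible choice of loops.** Subdivide $X$ into small cubes, and let $U_v$ be the open star of the vertex $v$. Call distinct vertices *neighbours* if their stars meet. Each vertex has at most $\Delta$ neighbours, where $\Delta$ is independent of the subdivision.

For $x\in\tilde X$, let $T(x)$ be the set of $v$ such that $x$ lies over $U_v$. For $v\in T(x)$, let $u_{v,x}$ be the colouring at the lift of $v$ that lies in the same sheet over $U_v$ as $x$. Replace these finitely many pairs of opposite colourings by close polygonal approximations, keeping (3.1). Let $Z_v$ be the closed interface of $u_{v,x}$. For neighbours $v,v'$ put
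$$
E_{vv'}=Z_v\cup Z_{v'}\cup\{u_{v,x}\ne u_{v',x}\}.
$$
This set does not depend on $x$, because $U_v\cap U_{v'}$ is connected. By uniform continuity, we can make the areas of all the sets $E_{vv'}$ as small as we like.

We claim that we can then choose one test loop $\gamma_v$ for each $v$ so that:

- **(a)** $\gamma_v$ is good for $u_{v,x}$ and meets $Z_v$ in finitely many points, none of them a corner or a self-crossing of $\gamma_v$;
- **(b)** for neighbours $v,v'$, the two loops have different values of $s$, and $\gamma_v\cap\gamma_{v'}\cap E_{vv'}=\emptyset$.

Almost every good loop satisfies (a). Indeed, as $\theta$ varies, its corners and self-crossings move on circles, and each circle meets $Z_v$ in a finite set.

Say that a pair of loops *conflicts* for $v,v'$ if it violates (b). Each map $(s,\theta)\mapsto(s,\theta+2\pi is)$ preserves $\nu$. So, for every $s_0\in(0,\frac12)$, the conflicting pairs have measure at most
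$$
C\mu\big((0,s_0)\big)+C(W/s_0+2)^2\operatorname{area}(E_{vv'}).
$$
Fix $\varepsilon>0$ with $2\Delta\varepsilon<\eta/p$. Choose $s_0$, and then the subdivision and the approximations, so that this bound is at most $\varepsilon^2$.

Call a loop *admissible* for $v$ if it satisfies (a) and, for each neighbour of $v$, the loops conflicting with it have measure at most $\varepsilon$. By Markov's inequality, the admissible loops have measure at least $\eta/p-\Delta\varepsilon$. Now choose admissible loops one vertex at a time. The earlier choices exclude a set of measure at most $\Delta\varepsilon$, so a choice is always available. This proves the claim.

**Step 3: labels.** For $x\in\tilde X$, let $G_x=\bigcup_{v\in T(x)}\gamma_v$. This is a finite plane graph, whose vertices are the corners, self-crossings and mutual intersections of the loops. By (a) and (b), the colourings $u_{v,x}$ give each vertex $a$ a well-defined sign $\sigma_x(a)$.

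The *cost* of an edge of $\gamma_v$ is the number of sign changes of $u_{v,x}$ on it. The cost $c(\beta)$ of a walk $\beta$ is the sum of the costs of its edges. It is even exactly when the two ends of $\beta$ have the same sign.

Let $\gamma$ be the loop of $G_x$ with the largest parameter $s$. The whole graph lies in the annulus $\cos\pi s\le|z|\le1$, and each full chord of $\gamma$ meets both boundary circles of this annulus. Therefore:

$(*)$ *Each full chord of $\gamma$ meets every closed walk in $G_x$ that has nonzero winding number about $0$.*

In particular, $G_x$ is connected.

Let $2m$ be the least cost of a simple cycle in $G_x$ surrounding $0$. A closed walk decomposes into simple cycles and edges traversed back and forth, and a simple cycle has winding number $0$ or $\pm1$. Hence every closed walk has even, nonnegative *excess*
$$
e(\beta)=c(\beta)-2m\operatorname{wind}(\beta).
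$$
A *critical cycle* is a simple cycle with winding number $1$ and excess $0$. Let $2k$ be the least excess of a closed walk that meets both $\partial D$ and some critical cycle. We call $(m,k)$ the *label* of $x$. It is also the label of $-x$.

*The label belongs to $Y(\varphi)$.* To see this, let $\alpha$ be a critical cycle. By $(*)$, choose a vertex $a_i\in\alpha$ on each of the $N$ full chords of $\gamma$. These vertices cut $\gamma$ into walks $\beta_i$ from $a_i$ to $a_{i+1}$, with indices mod $N$, and each $\beta_i$ meets $\partial D$. Close $\beta_i$ by the forward arc $\alpha_i$ of $\alpha$ from $a_{i+1}$ to $a_i$. The arcs $\alpha_i$ together form a multiple of $\alpha$, so
$$
e(\gamma)=\sum_ie(\beta_i\alpha_i)\ge2kN .
$$
Since $\gamma$ is good,
$$
2N\varphi(s)>c(\gamma)\ge2mW+2kN\ge2N(ms+k).
$$
Thus $(m,k)\in Y(\varphi)$.

**Step 4: phases.** Let $B$ be the set of points with a given label $(m,k)$. Fix the branch $\arg\in[0,2\pi)$. For a walk $\beta$ from $a$ to $b$, define the integer $\operatorname{wind}(\beta)$ by writing its total change of argument as $\arg b-\arg a+2\pi\operatorname{wind}(\beta)$. This extends the excess additively to all walks.

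For $x\in B$, let $\delta_x(a,b)$ be the least excess of a walk from $a$ to $b$ in $G_x$. Since closed walks have nonnegative excess, $\delta_x$ is finite and vanishes on the diagonal. It satisfies the triangle inequality and $(-1)^{\delta_x(a,b)}=\sigma_x(a)\sigma_x(b)$.

Call a critical cycle *outer* if some closed walk of excess $2k$ meets both it and $\partial D$. Let $A_x$ be the set of vertices of outer cycles.

*Any two points of $A_x$ are linked.* The vertices of one critical cycle are linked, so it suffices to link two disjoint outer cycles $\alpha$ and $\alpha'$. Both surround $0$, so we may assume that $\alpha'$ lies inside $\alpha$. Take a closed walk of excess $2k$ that starts on $\alpha'$ and meets $\partial D$. By the Jordan curve theorem it has the form $\beta_1\beta_2\beta_3$, where $\beta_2$ meets $\partial D$ and runs from some $a\in\alpha$ to some $b\in\alpha$. Write $\alpha=\alpha_1\alpha_2$, with $\alpha_1$ from $a$ to $b$ and $\alpha_2$ from $b$ to $a$. Then
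$$
e(\beta_1\alpha_1\beta_3)+e(\beta_2\alpha_2)=2k.
$$
The second term is at least $2k$, by the definition of $k$. So the closed walk $\beta_1\alpha_1\beta_3$ has excess $0$, and it links $\alpha'$ to $\alpha$.

This verifies condition (1) of Lemma 2.2. If $x'$ is near $x$, then $T(x')\supset T(x)$, so $G_{x'}$ contains $G_x$ with the same signs and costs. If also $x'\in B$, then excesses are unchanged and outer cycles remain outer. This verifies condition (2). Hence $B$ is a union of two elementary sets.

If $m=0$, then $\delta_x\ge0$, so $\delta_x$ vanishes on $A_x\times A_x$. All points of $A_x$ then have the same sign, and this sign shows that $B$ itself is elementary.

A label with $m>0$ accounts for the two points $(\pm m,k)$ of $Y(\varphi)$. Therefore $\tilde X$ is a union of at most $\#Y(\varphi)\le p$ elementary sets. This is the desired contradiction. ∎

## 4. The upper bound

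An algebraic curve of degree $q$ meets a general line at most $q$ times. We will find a $p$-sweepout by curves for which topology forces many of these intersections to lie outside $D$.

Put $q=2p$ and $J=\binom{q+2}2$. Let $S^{J-1}$ be the unit sphere in the space of real homogeneous polynomials $f(z_1,z_2,z_3)$ of degree $q$. We regard $D$ as lying in the chart $z_3=1$ of $\mathbb{RP}^2$. The map $(\theta,y)\mapsto[\cos\theta:\sin\theta:\cos y]$ parametrizes the complement of the open disk. Set
$$
F(\theta,y)=f(\cos\theta,\sin\theta,\cos y).
$$
This is a nonzero trigonometric polynomial, even in $y$. Since $q$ is even, it is periodic under the lattice $\Lambda$ generated by $(\pi,\pi)$ and $(\pi,-\pi)$. Its frequencies $(m,j)$ satisfy $|m|+|j|\le q$ and lie in
$$
\Lambda^*=\{v:\langle v,\Lambda\rangle\subset2\pi\mathbb Z\}=\{(m,j)\in\mathbb Z^2:m+j\text{ even}\}.
$$

### 4.1. The exterior polygon

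A *path* is a piecewise smooth curve $\gamma$ in $\mathbb R^2$ such that $F\ne0$ at its ends and corners, and all zeros of $F\circ\gamma$ have finite order. Its *cost* $c(\gamma)$ is the number of these zeros, counted with multiplicity. The cost is even exactly when $F$ has the same sign at both ends. By Rolle's theorem,
$$
\text{the cost does not increase under sufficiently small smooth perturbations of $f$ and $\gamma$.} \tag{4.1}
$$
A *loop of class* $w\in\Lambda$ is a path from some point $a$ to $a+w$, viewed on the torus $\mathbb R^2/\Lambda$. Let $\|w\|_f$ be the least cost of a loop of class $w$.

**Lemma 4.1.** *The function $\|\cdot\|_f$ extends to a seminorm on $\mathbb R^2$, and*
$$
\|w\|_f=\frac1\pi\max_{v\in P_f}\langle v,w\rangle
$$
*for a possibly degenerate convex polygon $P_f\subset\{|m|+|j|\le q\}$ with vertices in $\Lambda^*$. This polygon is symmetric in both axes. Moreover, $P_{f'}\subset P_f$ for all $f'$ near $f$.*

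*Proof.* Two loops with linearly independent classes intersect on the torus. The first passes through only finitely many zeros of $F$, and a small generic translate of the second avoids these points. The loops then meet where $F\ne0$ and can be concatenated. By (4.1), this gives the triangle inequality for independent classes.

Next let $w$ be primitive, and take a loop of class $nw$ with $n\ge1$. Round its corners and perturb it to an immersion with finitely many transverse double points. Translate it slightly so that $F\ne0$ at the double points, and resolve each of them compatibly with the orientation. These steps do not increase the total cost. We obtain disjoint simple loops of total class $nw$. Disjoint essential simple loops on a torus are parallel, so at least $n$ of these loops have class $\pm w$. Hence $\|nw\|_f\ge n\|w\|_f$, and the reverse inequality is clear.

Thus $\|\cdot\|_f$ is homogeneous and subadditive on $\Lambda$, and it extends to a seminorm. Its values on $\Lambda$ are even. By a theorem of Thurston [T] (see also [dlS]), a seminorm that is integer-valued on a lattice is the maximum of finitely many linear forms that are integer-valued on that lattice. Applied to $\frac12\|\cdot\|_f$, this gives $P_f$.

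On a generic straight loop of class $w$, the function $F$ is a nonzero trigonometric polynomial of degree at most $\frac1{2\pi}\max_{|m|+|j|\le q}\langle(m,j),w\rangle$. It has at most twice that many zeros. This gives the stated inclusion. The symmetries follow by reversing loops and from the evenness of $F$ in $y$.

Finally, $P_f$ is the intersection of finitely many supporting half-planes with normals in $\Lambda$. Applying (4.1) to minimizing loops in these classes gives $P_{f'}\subset P_f$ for $f'$ near $f$. ∎

**Lemma 4.2.** *Each set $B_P=\{f\in S^{J-1}:P_f=P\}$ is a union of two elementary sets. If $P$ has a vertex on the axis $m=0$, then $B_P$ is elementary.*

*Proof.* Fix a vertex $v$ of $P$, taking $v=0$ if $P=\{0\}$. For $f\in B_P$ and points $a,b$ where $F\ne0$, put
$$
\delta_f(a,b)=\min\Big\{c(\gamma)-\tfrac1\pi\langle v,w\rangle:\ w\in\Lambda,\ \gamma\text{ a path from }a\text{ to }b+w\Big\}.
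$$
Call the minimized quantity the *excess*. Loops have nonnegative excess by Lemma 4.1. So $\delta_f$ is finite, vanishes on the diagonal, and satisfies the triangle inequality. Put $\sigma_f=\operatorname{sgn}F$. Since $\frac1\pi\langle v,w\rangle$ is even, $(-1)^{\delta_f(a,b)}=\sigma_f(a)\sigma_f(b)$.

Let $A_f\subset\mathbb R^2$ be the set of starting points of loops with nonzero class and zero excess. The normal cone of $P$ at $v$ has nonempty interior, so such loops exist in two independent classes.

We show that any $a,b\in A_f$ are linked. Suppose first that their loops have independent classes. Translate the second loop slightly, so that it meets the first where $F\ne0$, and reconnect it to $b$ by a short segment of cost zero. By (4.1) its excess is still zero. The concatenation of the two loops passes through $a$ and $b$ and has zero excess, so $a$ and $b$ are linked. If the two classes are parallel, both points are linked to the starting point of a zero-excess loop in an independent class.

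Thus condition (1) of Lemma 2.2 holds. Condition (2) follows from (4.1), because loops have nonnegative excess for every $f'\in B_P$. This proves the first assertion.

Now suppose $v=(0,j)$, and write $\bar a=(\theta,-y)$ for $a=(\theta,y)$. Reflecting a path and reversing its direction preserves its excess. Hence $A_f$ is invariant under reflection, and $\delta_f(\bar b,\bar a)=\delta_f(a,b)$. Since $F(\bar a)=F(a)$, the number $H(a)=\frac12\delta_f(\bar a,a)$ is an integer. Additivity on $A_f$ gives
$$
2H(b)=\delta_f(\bar b,\bar a)+2H(a)+\delta_f(a,b),
$$
so $H(b)-H(a)=\delta_f(a,b)$. Therefore $(-1)^{H(a)}\sigma_f(a)$ is independent of $a\in A_f$. It is an odd, locally constant function of $f\in B_P$. ∎

Let $Q(P)$ be the number of points $(m,j)\in P\cap\Lambda^*$ with $j\ge0$. For the full square $|m|+|j|\le q$ this number is $J$. Thus $1\le Q(P_f)\le J$.

**Lemma 4.3.** *The set $K=\{f:Q(P_f)\ge J-p\}$ is closed, and $\lambda^p\ne0$ on every neighbourhood of $K/\pm$ in $\mathbb{RP}^{J-1}$.*

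*Proof.* Closedness follows from the last assertion of Lemma 4.1.

We assign a level to each elementary set given by Lemma 4.2. If $P$ has a vertex with $m=0$, give $B_P$ the level $Q(P)$. Otherwise $Q(P)\ge3$, and we give the two pieces of $B_P$ the levels $Q(P)$ and $Q(P)-1$.

Suppose that $P'\subsetneq P$ both occur. Then $P'$ omits a vertex $(m,j)$ of $P$, and by symmetry it omits all the points $(\pm m,\pm j)$. So $Q(P')\le Q(P)-1$. If $P$ has no vertex with $m=0$, then $Q(P')\le Q(P)-2$. Hence distinct pieces of the same level belong to incomparable polygons.

By Lemma 4.1, the pieces of a given level are therefore disjoint and relatively open in their union. So this union is elementary. It follows that the complement of $K$ is a union of $J-p-1$ elementary sets. By (2.4), $\lambda^{J-p-1}$ vanishes on the complement of $K/\pm$. If $\lambda^p$ vanished on a neighbourhood of $K/\pm$, then $\lambda^{J-1}$ would vanish on $\mathbb{RP}^{J-1}$, which is false. ∎

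### 4.2. Counting zeros inside the disk

Let $N_f(s,\theta)$ be the number of zeros of $f$ on the open chord $\ell(s,\theta)$, counted with multiplicity.

**Lemma 4.4.** *For each $f\in K$ there is a configuration $\Gamma$ with $I(\Gamma)\le p$ such that*
$$
\frac1{4\pi}\int_0^{2\pi}N_f(s,\theta)\,d\theta\le\varphi_\Gamma(s)\qquad\text{for all }s\in(0,\tfrac12).
$$

*Proof.* Any path from $a$ to $b$ can be closed up on the torus at cost at most $4q$. To do so, move its ends slightly, and add a generic horizontal segment and a generic vertical segment, each shorter than $2\pi$. Hence
$$
\|b-a\|_f\le c(\gamma)+C_q \tag{4.2}
$$
for every path $\gamma$ from $a$ to $b$.

Fix $s$. The arc
$$
y\mapsto\big(\theta+\arccos(\cos\pi s\,\cos y),\ y\big),\qquad0\le y\le\pi,
$$
parametrizes the part of the projective line through $\ell(s,\theta)$ that lies outside the open disk. The parametrization is injective, and it is regular for $0<y<\pi$. The displacement of the arc is $\xi=(\pi-2\pi s,\pi)$.

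The translates of this arc by $i\xi$, $i\in\mathbb Z$, join to form a graph $\mathcal C$ over the $y$-axis. Modulo $\Lambda$, the $i$-th translate is the arc belonging to the chord $\ell(s,\theta_i)$, where $\theta_i=\theta-2\pi is$.

Write $f=(z_1^2+z_2^2-z_3^2)^tf_1$ with $t$ maximal, so that $F=(\sin y)^{2t}F_1$. The polynomial $f_1$ has finitely many zeros on $\partial D$. So, for all but countably many $\theta$, the function $F_1$ is nonzero at every corner of $\mathcal C$. For such $\theta$, the restriction of $f$ to each of our lines vanishes to order exactly $t$ at both ends of the chord. The interior of the $i$-th arc therefore carries at most $q-2t-N_f(s,\theta_i)$ zeros of $F$.

Round each corner within the region $F_1\ne0$, keeping $\mathcal C$ a graph over the $y$-axis. Each corner then contributes one zero of order $2t$. Applying (4.2) to $n$ consecutive arcs gives
$$
n\|\xi\|_f\le\sum_{i=0}^{n-1}\big(q-N_f(s,\theta_i)\big)+C_q' .
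$$
Average over $\theta$, divide by $2n$, and let $n\to\infty$. By Lemma 4.1,
$$
\frac1{4\pi}\int_0^{2\pi}N_f\,d\theta\le\frac{q-\|\xi\|_f}2=\min_{\substack{(m,j)\in P_f\cap\Lambda^*\\ j\ge0}}\Big(|m|s+\frac{q-|m|-j}2\Big)=:\varphi(s).
$$

The substitution $k=(q-|m|-j)/2$ identifies the points in this minimum with a subset $S$ of the $J$-element set
$$
\mathcal T=\{(m,k)\in\mathbb Z\times\mathbb Z_{\ge0}:|m|+2k\le q\}.
$$
Since $f\in K$, the set $S$ omits at most $p$ points of $\mathcal T$. In particular, it contains a point with $k=0$. By Lemma 2.1(b), $\varphi=\varphi_\Gamma$ for some $\Gamma$.

The set $Y(\varphi)$ is disjoint from $S$, so it has at most $p$ points in $\mathcal T$. It is also closed under decreasing $|m|$ or $k$. If it contained a point outside $\mathcal T$, a monotone lattice path from the origin to that point would give at least $q/2+1>p$ points of $Y(\varphi)\cap\mathcal T$. Hence $Y(\varphi)\subset\mathcal T$, and $I(\Gamma)=\#Y(\varphi)\le p$. ∎

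### 4.3. Proof of Theorem A

Let $L_p$ be the maximum in the theorem. Proposition 3.1, Lemma 2.1(a) and (2.2) give $\omega_p(D)\ge L_p$.

For the reverse inequality, fix $r<1$ and $\varepsilon>0$. Let $N_f^r(s,\theta)$ count the zeros of $f$, with multiplicity, on the compact segment $\ell(s,\theta)\cap\{|z|\le r\}$. Put
$$
\mathcal L_r(f)=\frac12\int N_f^r\,d\nu .
$$
If $f_i\to f$, then almost every chord satisfies $N^r_{f_i}\le q$ for all $i$ and $\limsup_iN^r_{f_i}\le N^r_f$. By Fatou's lemma, $\mathcal L_r$ is upper semicontinuous. By Lemma 4.4 and (2.2), $\mathcal L_r\le L_p$ on $K$.

Choose a compact polyhedral neighbourhood $X$ of $K/\pm$ in $\mathbb{RP}^{J-1}$ on which $\mathcal L_r<L_p+\varepsilon$. Like any compact polyhedron, it is homeomorphic to a cubical complex. By Lemma 4.3, $\lambda^p\ne0$ on $X$.

For $f\in\tilde X$, define $u_f(z)=\operatorname{sgn}f(rz,1)$ on $D$. This family is odd and $L^1$-continuous. It has no concentration of mass, because by Crofton's formula a curve of degree $q$ has length $O(q\rho)$ in a ball of radius $\rho$. So it is a $p$-sweepout.

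By (2.1), the perimeter of $\{f>0\}$ in $\{|z|<r\}$ is at most $\mathcal L_r(f)$. Hence $\mathbf M(u_f)\le C_r(L_p+\varepsilon)$, where $C_r$ is the $g$-Lipschitz constant of the dilation $rD\to D$. Since $C_r\to1$ as $r\to1$, we obtain $\omega_p(D)\le L_p$. ∎

*Remark.* As a spherical cap tends to the unit hemisphere, $\operatorname{length}(\Gamma)$ tends to $\pi d'$, where $d'=d+2\sum k_a$. Since $\varphi_\Gamma(s)\ge d's$, we have $I(\Gamma)\ge\binom{d'+1}2$, with equality for $d'$ diameters. So the formula tends to $\pi\lfloor(\sqrt{1+8p}-1)/2\rfloor$, in agreement with [MK].

## 5. Proof of Theorem B

For large $R$, put $\varphi_R(s)=\frac R\pi\sin\pi s$. Then $\int\varphi_R\,d\mu=\pi R/2$. For $x\ge0$, let
$$
h(x)=\max_{0\le s\le1/2}\big(\varphi_R(s)-xs\big).
$$
This convex function vanishes for $x\ge R$. For $0\le x<R$,
$$
h(x)=\frac1\pi\Big(\sqrt{R^2-x^2}-x\arccos\frac xR\Big),\qquad h''(x)=\frac1{\pi\sqrt{R^2-x^2}} .
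$$
Also $|h'|\le\frac12$ and $\int_0^Rh=R^2/8$. The same function governs the count of Laplace eigenvalues of the disk [CdV].

**Lower bound.** We have $\#Y(\varphi_R)=\sum_{|m|<R}\lceil h(|m|)\rceil$. Write $\lceil t\rceil=t+\frac12+\psi(-t)$, where $\psi(t)=t-\lfloor t\rfloor-\frac12$. The trapezoid rule gives $\sum_m h(|m|)=R^2/4+O(1)$.

We use van der Corput's estimate [K, Chapter 2]: if $|\phi''|\asymp\kappa\le1$ on an interval of length $\ell$, then the sum of $\psi(\phi(m))$ over the integers in that interval is $O(\ell\kappa^{1/3}+\kappa^{-1/2})$.

Apply this to $\phi=-h$ on the dyadic intervals where $R-x\asymp\ell$, for $1\le\ell\le R$. There $\kappa\asymp(R\ell)^{-1/2}$, so the errors add up to $O(R^{2/3})$. Hence
$$
\#Y(\varphi_R)=R^2/4+R+O(R^{2/3}).
$$
This is at most $p$ when $R=2\sqrt p-2-Cp^{-1/6}$, for a suitable constant $C$ and all large $p$. Proposition 3.1 gives
$$
\omega_p(D)\ge\pi R/2=\pi\sqrt p-\pi-O(p^{-1/6}).
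$$

**Upper bound.** Let $\Gamma$ be any configuration, and put $x_i=i-\frac12$. By (2.3),
$$
\frac R\pi\operatorname{length}(\Gamma)-I(\Gamma)=\sum_{i\ge1}\Big(2\big(\varphi_R(\beta_i)-x_i\beta_i\big)-1+\frac1{\operatorname{den}\beta_i}\Big).
$$
The terms with $x_i>R$ are nonpositive. The line $x\mapsto\varphi_R(\beta)-x\beta$ is tangent to $h$ at $x=R\cos\pi\beta$, and $h''\ge1/(\pi R)$ on $[0,R)$. So each term with $x_i\le R$ is at most $2h(x_i)-1+E_i$, where
$$
E_i=\max\Big(0,\ \frac1{\operatorname{den}\beta_i}-\frac{(x_i-R\cos\pi\beta_i)^2}{\pi R}\Big).
$$
By convexity, $\sum_i2h(x_i)\le2\int_0^Rh=R^2/4$.

It remains to bound $\sum_{x_i\le R}E_i$. The indices with $\operatorname{den}\beta_i>R^{1/3}$ contribute $O(R^{2/3})$. For each $n\le R^{1/3}$, there are at most $n$ fractions $\beta\in[0,\frac12]$ with denominator $n$. Each of them gives $E_i>0$ for at most $2\sqrt{\pi R/n}+1$ indices, and then $E_i\le1/n$. These indices therefore contribute at most
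$$
\sum_{n\le R^{1/3}}\big(2\sqrt{\pi R/n}+1\big)=O(R^{2/3}).
$$
Thus, uniformly in $\Gamma$,
$$
\frac R\pi\operatorname{length}(\Gamma)\le I(\Gamma)+\frac{R^2}4-R+O(R^{2/3}).
$$
Take $R=2\sqrt p$ and $I(\Gamma)\le p$. Theorem A gives $\omega_p(D)\le\pi\sqrt p-\pi+O(p^{-1/6})$. ∎

## References

- [AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.
- [CC] O. Chodosh, S. Cholsaipant, *The p-widths of a polygon*, arXiv:2505.03047.
- [CCFHR] K. Choi, D. Cristofaro-Gardiner, D. Frenkel, M. Hutchings, V. Ramos, *Symplectic embeddings into four-dimensional concave toric domains*, J. Topol. 7 (2014).
- [CdV] Y. Colin de Verdière, *On the remainder in the Weyl formula for the Euclidean disk*, Sémin. Théor. Spectr. Géom. 29 (2010–2011).
- [CM] O. Chodosh, C. Mantoulidis, *The p-widths of a surface*, Publ. Math. IHÉS 137 (2023); arXiv:2107.11684.
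- [D] S. Donato, *The first p-widths of the unit disk*, J. Geom. Anal. 32 (2022); arXiv:2002.06724.
- [dlS] M. de la Salle, *On norms taking integer values on the integer lattice*, C. R. Math. 354 (2016).
- [DM] S. Donato, R. Montezuma, *The first width of non-negatively curved surfaces with convex boundary*, J. Geom. Anal. 34 (2024).
- [G] L. Guth, *Minimax problems related to cup powers and Steenrod squares*, Geom. Funct. Anal. 18 (2009).
- [K] E. Krätzel, *Lattice Points*, Kluwer, 1988.
- [LMN] Y. Liokumovich, F. C. Marques, A. Neves, *Weyl law for the volume spectrum*, Ann. of Math. 187 (2018); arXiv:1607.08721.
- [LW] Y. Liu, J. Wei, *A complete classification of finite Morse index solutions to elliptic sine-Gordon equation*, arXiv preprint, June 2018.
- [MK] J. Marx-Kuo, *The p-widths of the hemisphere*, arXiv:2603.17734.
- [MSS] J. Marx-Kuo, L. Sarnataro, D. Stryker, *Improved index and intersection bounds for min-max geodesics*, arXiv:2611.08450.
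- [R] V. Ramos, *Symplectic embeddings and the Lagrangian bidisk*, Duke Math. J. 166 (2017).
- [S] A. Sun, *Widths of two-dimensional tori and their finite quotients*, arXiv:2611.41775.
- [Sa] L. Santaló, *Integral Geometry and Geometric Probability*, Addison-Wesley, 1976.
- [Sch] A. Schrijver, *Graphs on the torus and geometry of numbers*, J. Combin. Theory Ser. B 58 (1993).
- [T] W. Thurston, *A norm for the homology of 3-manifolds*, Mem. Amer. Math. Soc. 59 (1986), no. 339.
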